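\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcounter{paragr}[subsection]
\renewcommand{\theparagr}{\thesubsection.\arabic{paragr}}
\newcommand{\pg}{\par\medskip\refstepcounter{paragr}\noindent\textbf{\theparagr.}\ }
\newcommand{\pgt}[1]{\pg\textbf{#1.}\ }
\newtheorem{theorem}{Theorem}[paragr]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\lambda}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
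\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\vol}{vol}

\title{The Ichino-Ikeda and Gan-Gross-Prasad conjectures for unitary groups:\\ beyond the tempered case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Ichino-Ikeda formula for $U_n\times U_{n+1}$ for every cuspidal representation with generic Arthur parameter, without any temperedness hypothesis. The local periods, whose defining integrals need not converge, are obtained by analytic continuation, and we show that they are finite and detect local distinction. We then disprove the extension to non-generic Arthur parameters of the global Gan-Gross-Prasad criterion for an individual representation. For every $n\geq 4$ we construct a cuspidal representation of $U_n\times U_{n+1}$ whose period vanishes, although its parameter is relevant, it is distinguished at every place, and the predicted quotient of $L$-values is non-zero.
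\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Ichino-Ikeda conjecture for all generic parameters}

\pg
Beuzart-Plessis, Chaudouard and Zydor \cite{BPCZ} proved the global Gan-Gross-Prasad conjecture \cite{GGP12} for all cuspidal representations of $U_n\times U_{n+1}$ with generic Arthur parameter. They also proved its refinement, conjectured by Ichino-Ikeda \cite{II} and N.~Harris \cite{Har}, for those that are tempered at every place. That the two classes coincide is a case of the generalized Ramanujan conjecture, which is open. Our first aim is to prove the refinement for the whole of the first class. Our second aim is to show that the conjectural criterion for non-generic parameters is false.

\pg
Let $E/F$ be a quadratic extension of number fields, $\A$ the ad\`ele ring of $F$ and $\eta$ the quadratic character of $\A^\times$ attached to $E$. We write $\cH_n$ for the set of classes of non-degenerate Hermitian spaces of dimension $n\geq1$ over $E$, and $h_0$ for the line $E$ with its norm form. For $h\in\cH_n$ put
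\[
U_h=U(h)\times U(h\oplus h_0),
\]
and let $U'_h\subset U_h$ be the diagonal copy of $U(h)$. The period and the Petersson norm of a cusp form $\varphi$ on $[U_h]=U_h(F)\backslash U_h(\A)$ are
\[
\cP_h(\varphi)=\int_{[U'_h]}\varphi(g)\,dg,\qquad (\varphi,\varphi)_{\rm Pet}=\int_{[U_h]}|\varphi(g)|^2\,dg,
\]
both taken for the Tamagawa measures, normalized as in \cite[\S2.3]{BPCZ}. A representation of $U_h(F_v)$ is \emph{distinguished} if it carries a non-zero continuous $U'_h(F_v)$-invariant linear form.

\pgt{Generic parameters}
Let $G_k=\mathrm{Res}_{E/F}\GL_k$ and $G=G_n\times G_{n+1}$. Following \cite{BPCZ}, a \emph{Hermitian Arthur parameter} of $G$ is an automorphic representation $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ in which $\Pi_k$ is an isobaric sum of $r_k$ distinct conjugate self-dual cuspidal representations whose $L$-functions of type $\As^{(-1)^{k+1}}$ have a pole at $s=1$. Put $S_\Pi=(\mathbb Z/2\mathbb Z)^{r_n+r_{n+1}}$. A cuspidal representation $\sigma$ of $U_h(\A)$ has \emph{generic parameter} $\Pi$ if $\Pi_v$ is the base change of $\sigma_v$ for almost all places $v$ that split in $E$. We set
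\[
\cL(s,\Pi)=\prod_{i=1}^{n+1}L(s+i-\half,\eta^i)\,\frac{L(s,\Pi)}{L(s+\half,\Pi,\As')},
\]
where $L(s,\Pi)=L(s,\Pi_n\times\Pi_{n+1})$ and $L(s,\Pi,\As')=L(s,\Pi_n,\As^{(-1)^n})L(s,\Pi_{n+1},\As^{(-1)^{n+1}})$. The latter is the adjoint $L$-function of $\sigma$. Global $L$-functions are completed, and the same notation is used for local factors.

\pgt{Local periods}\label{S:local}
Fix a place $v$. An irreducible representation $\sigma_v$ of $U_h(F_v)$ is the Langlands quotient of a standard module $\Ind_P(\tau_{\la_0})$, with $\tau$ an irreducible tempered representation of a Levi factor of $P$. Here, if the Levi factor has $d$ general linear factors and $\la\in\CC^d$, then $\tau_\la$ is the twist of $\tau$ by $|\det|^{\la_i}$ on the $i$-th of them. The absolute value is that of $E_v$ if $E_v$ is a field, and that of $F_v$ otherwise. We call $\sigma_v$ \emph{almost tempered} if $\la_0$ lies in
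\[
\Omega=\{\la\in\CC^d : |\Re\la_i|<\half\text{ for all }i\}.
\]
The standard module is then irreducible. All local components of a cuspidal representation with generic parameter are almost tempered (see \S\ref{ss:class}).

We realize $\sigma_\la=\Ind_P(\tau_\la)$ and its contragredient on fixed spaces $X$ and $X^\vee$ by restriction to a maximal compact subgroup, and we write $\Pi_\la$ for the base change of $\sigma_\la$. The integral
\[
\alpha_\la(x,x^\vee)=\int_{U'_h(F_v)}\langle\sigma_\la(g)x,x^\vee\rangle\,dg,\qquad x\in X,\ x^\vee\in X^\vee,
\]
converges and is holomorphic in $\la$ when $\Re\la$ is small. Put $\alpha_\la^\natural=\cL(\half,\Pi_\la)^{-1}\alpha_\la$.

\begin{theorem}\label{thm:local}
Let $\sigma_v$ be almost tempered.
\begin{enumerate}
\item For all $x,x^\vee$, the function $\la\mapsto\alpha^\natural_\la(x,x^\vee)$ extends meromorphically to $\Omega$ and is holomorphic at $\la_0$. The bilinear form $\alpha^\natural_{\la_0}$ on $\sigma_v\times\sigma_v^\vee$ is continuous and $U'_h(F_v)$-invariant in each variable.
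\item The form $\alpha^\natural_{\la_0}$ is non-zero if and only if $\sigma_v$ is distinguished.
\end{enumerate}
\end{theorem}

If $\sigma_v$ has an invariant inner product $(\cdot,\cdot)_v$, we define its \emph{normalized local period} by
\[
\cP^\natural_{h,\sigma_v}(\varphi_v,\varphi'_v)=\alpha^\natural_{\la_0}\bigl(\varphi_v,(\cdot,\varphi'_v)_v\bigr).
\]
For tempered $\sigma_v$ this is the definition of \cite{Har} and \cite{BPCZ}.

\pgt{The global formula}
Choose the measures on the groups $U'_h(F_v)$ so that their product is the Tamagawa measure.

\begin{theorem}\label{thm:II}
Let $\sigma$ be any cuspidal automorphic representation of $U_h(\A)$ with generic parameter $\Pi$. For every non-zero $\varphi=\otimes'_v\varphi_v\in\sigma$,
\[
\frac{|\cP_h(\varphi)|^2}{(\varphi,\varphi)_{\rm Pet}}=|S_\Pi|^{-1}\,\cL(\half,\Pi)\prod_v\frac{\cP^\natural_{h,\sigma_v}(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v}.
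\]
For almost all $v$ the factor at $v$ equals $\vol(U'_h(\cO_v))$.
\end{theorem}

\begin{remark}
For everywhere tempered $\sigma$ this is \cite[Theorem 1.1.6.1]{BPCZ}, which completed the work of \cite{Zh2}, \cite{BP21} and \cite{BPLZZ}. The later formulas for Bessel periods \cite{BPC} and Fourier-Jacobi periods \cite{BLX} also assume temperedness. The known bounds towards the Ramanujan conjecture allow an exponent of $\Pi_{n,v}$ and one of $\Pi_{n+1,v}$ to add up to $\half$ or more, so they exclude neither the divergence of the local integral nor a pole of $L(s,\Pi_v)$ at $\half$. Ichino and Ikeda already proposed in \cite{II} to treat non-tempered components by analytic continuation. For Whittaker periods, where the local integrals are entire, such an argument is carried out in \cite{Mor}.
\end{remark}

\subsection{The Gan-Gross-Prasad conjecture for non-generic parameters}

\pg\label{S:conj}
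One would like to drop the genericity hypothesis as well. A general cuspidal representation $\sigma$ of $U_h(\A)$ has an Arthur parameter $\Psi=(\Psi_n,\Psi_{n+1})$, determined by almost all of its local components. Each $\Psi_k$ is a formal sum of terms $\pi[a]$, where $\pi$ is cuspidal and $[a]$ is the $a$-dimensional irreducible representation of the Arthur $\mathrm{SL}_2$. One calls $\Psi$ \emph{relevant} if
\[
\Psi_{n+1}=\boxplus_i\,\pi_i[a_i],\qquad \Psi_n^\vee=\boxplus_i\,\pi_i[b_i],\qquad a_i,b_i\geq0,\quad |a_i-b_i|=1 .
\]
Conjecture 9.1 of Gan, Gross and Prasad \cite{GGP20} (see also \cite[\S1.3]{CCW}) predicts that $\cP_h$ is non-zero on $\sigma$ if and only if the following conditions hold:
\begin{enumerate}
\item[(a)] $\Psi$ is relevant;
\item[(b)] $\sigma_v$ is distinguished for every $v$;
\item[(c)] the function $R(s,\Psi)=L(s+\half,\Psi_n\times\Psi_{n+1})/L(s+1,\Psi,\As')$ is non-zero at $s=0$.
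\end{enumerate}

\pgt{A counterexample}
These conditions are not sufficient.

\begin{theorem}\label{thm:counter}
Let $F$ be totally real, $E$ totally imaginary, and $n\geq4$. There are totally positive definite spaces $h,h'\in\cH_n$ and cuspidal automorphic representations $\sigma$ of $U_h(\A)$ and $\sigma'$ of $U_{h'}(\A)$, with the same Arthur parameter $\Psi$, such that:
\begin{enumerate}
\item $\Psi$ is relevant, and $R(s,\Psi)$ is holomorphic and non-zero at $s=0$;
\item $\sigma_v$ and $\sigma'_v$ are distinguished for every place $v$;
\item $\cP_h$ vanishes identically on $\sigma$, whereas $\cP_{h'}$ is non-zero on $\sigma'$.
\end{enumerate}
\end{theorem}

The groups are anisotropic, so no regularization is involved. Since $\sigma$ and $\sigma'$ behave differently, the criterion cannot be repaired by replacing (a) and (c) with any other condition on $\Psi$, for instance one using partial $L$-functions.

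\begin{remark}
Theta lifts and seesaw identities have been used to study non-tempered periods by Gan-Gurevich \cite{GG}, Gurevich-Szpruch \cite{GS} and Haan \cite{Haan}. Xue \cite{Xue26} relates such periods on unitary groups to Fourier-Jacobi periods, as we do. It is shown in \cite[\S7]{GGP20} that a local Arthur packet can have several distinguished members. The counterexamples of Chen, Chong and Wang \cite{CCW} concern a different statement, the necessity of relevance for local distinction.
\end{remark}

\begin{remark}
A weaker form of the conjecture asks only that, for relevant $\Psi$, condition (c) hold exactly when \emph{some} representation with parameter $\Psi$ has a non-zero period; see \cite{HK}. Theorem \ref{thm:counter} does not contradict it, and we do not settle it. We also leave aside non-generic parameters for $n\leq3$, and periods of higher corank.
\end{remark}

\subsection{On the proofs}

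\pg
The global comparison of trace formulas in \cite{BPCZ} does not use temperedness, so Theorem \ref{thm:II} is essentially a local problem. For tempered representations, Beuzart-Plessis \cite{BP21} identified the relative character built from $\alpha_\la$ with one on $G$. After normalization, the latter is holomorphic on all of $\Omega$. We carry this holomorphy back to the unitary group, and pass from characters to individual vectors using the irreducibility of $\sigma_{\la_0}$. At Archimedean places we only use transfer for a dense space of test functions, so we first show directly that $\alpha_\la$ continues meromorphically as a family of continuous forms.

\pg
In Theorem \ref{thm:counter}, the two factors of $\sigma$ come from theta lifts of representations $\pi_1,\pi_0$ of a unitary group in $n-2$ variables. A seesaw identity involves lifting $\theta(\pi_1)$ back to that group. Globally one recovers $\pi_1$, because spaces of cusp forms are semisimple. Locally one recovers the \emph{full} theta lift, which can be larger than $\pi_{1,v}$, and the extra part can carry an invariant form. For $n=4$, up to twists, $\pi_{1,v}$ is the Steinberg representation of $U(1,1)$, the extra constituent is the trivial representation, and $\pi_{0,v}$ is a supercuspidal summand of the Weil representation. We insert such a configuration at two places.

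\subsection{Outline of the paper}

Section \ref{sec:prelim} states the results we use on the classification of representations and on the Jacquet-Rallis comparison. Theorem \ref{thm:local} is proved in Section \ref{sec:local}. Section \ref{sec:theta} constructs the local configuration just described. Theorems \ref{thm:II} and \ref{thm:counter} are proved in Section \ref{sec:global}. Appendix \ref{app} contains the Archimedean continuation.

\section{Preliminaries}\label{sec:prelim}

Local representations are smooth, and of Casselman-Wallach type at Archimedean places. In local statements we drop the index $v$, so that $F$ is a local field of characteristic zero and $E$ is a quadratic \'etale $F$-algebra, and we identify groups with their $F$-points.

\subsection{Classification and local distinction}\label{ss:class}

\pgt{Global results}\label{S:class}
As in \cite{BPCZ}, we use the endoscopic classification \cite{Mok}, \cite{KMSW}, together with \cite{Ram}. We need the following statements about a unitary group over a number field.
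\begin{enumerate}
\item[(C1)] A cuspidal representation with generic parameter $\Pi$ occurs with multiplicity one in the discrete spectrum, and its base change at every place $v$ is $\Pi_v$.
\item[(C2)] If moreover $\Pi$ is cuspidal, then for any global Hermitian or skew-Hermitian space of the same dimension, every irreducible admissible representation of its ad\`elic unitary group with base change $\Pi_v$ at all $v$ occurs in the discrete spectrum.
\item[(C3)] An automorphic representation of a totally definite unitary group that is supercuspidal at two split places has a generic parameter, and this parameter is cuspidal (see also \cite{HL}).
\end{enumerate}
In (C1), the exponents of $\Pi_v$ lie in $(-\half,\half)$ by \cite{JS}. The local components are therefore almost tempered.

\pgt{Packets in families}\label{S:packet}
Let $F$ be local, and let $(P,\tau,\la_0)$ be the Langlands data of an almost tempered representation of $U_h$. For $\la\in\Omega$, the representation $\Pi_\la$ is induced from tempered representations twisted by the exponents $\pm\la_i$ and $0$. It is irreducible and generic, because the real parts of these exponents differ by less than $1$. The factor $L(1,\Pi_\la,\As')$ is holomorphic and non-zero on $\Omega$. Hence $\cL(\half,\Pi_\la)^{-1}$ is holomorphic on $\Omega$.

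Let $\mathfrak P$ be the finite set of pairs $(k,\tau')$, where $k\in\cH_n$ and $\tau'$ is an irreducible representation, with the same $L$-parameter as $\tau$, of the Levi subgroup of $U_k$ that has the same general linear factors. For almost all $\la\in i\RR^d$, and also for $\la=\la_0$, the representations $\Ind(\tau'_\la)$ with $(k,\tau')\in\mathfrak P$ are irreducible and distinct, and they are all the representations of the groups $U_k$ with base change $\Pi_\la$. This is the compatibility of the local correspondence with induction, together with the irreducibility of standard modules in a packet whose adjoint $L$-factor is regular at $1$. For the latter see \cite[Proposition 9.1 and Appendix B]{GI} in the $p$-adic case and \cite{SV} in the Archimedean case.

\pgt{The local Gan-Gross-Prasad theorem}\label{S:localGGP}
Each of the packets just described has exactly one distinguished member. Moreover, an irreducible tempered representation is distinguished if and only if the integral over $U'_k$ of one of its matrix coefficients is non-zero. See \cite{BP16} and \cite{BP20} for tempered packets, \cite[Proposition 9.3]{GI} and \cite{XueS} for generic packets, and \cite{JPSS}, \cite{Jac09}, \cite{Zh2} for split $E$.

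\subsection{Local relative characters}

\pg\label{S:char}
Let $\sigma_\la$ be a family of induced representations of a reductive group $U$, realized on a fixed space $X$, and let $K$ be the maximal compact subgroup used. For a continuous bilinear form $b$ on $X\times X^\vee$ and a Schwartz function $f\in\cS(U)$, put
\[
b[\sigma_\la(f)]=\sum_i b(\sigma_\la(f)e_i,e_i^\vee),
\]
where $(e_i)$ and $(e_i^\vee)$ are dual bases adapted to the $K$-types. As an element of $X\widehat\otimes X^\vee$, the operator $\sigma_\la(f)$ is holomorphic in $\la$ and continuous in $f$, locally uniformly in $\la$ (compare \cite[\S2.8]{BPCZ}). Let $\cO(\Omega)$ be the Fr\'echet space of holomorphic functions on $\Omega$. If $b_\la$ defines a continuous bilinear map $X\times X^\vee\to\cO(\Omega)$, it follows that $f\mapsto b_\la[\sigma_\la(f)]$ is a continuous map $\cS(U)\to\cO(\Omega)$.

We shall also use the density theorem. Given finitely many inequivalent irreducible representations, and an operator on each that is $K$-finite on both sides, there is an $f\in C_c^\infty(U)$, $K$-finite on both sides, acting by these operators.

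\pgt{The linear group}
We take the characters and measures of \cite[\S2.3 and \S10.3]{BPCZ}. Let $N$ be the standard maximal unipotent subgroup of $G$, $\psi_N$ its generic character, and $Q$ the product of the two mirabolic subgroups. Let $N'$ and $Q'$ be their intersections with $G'=\GL_n(F)\times\GL_{n+1}(F)$, and let $H\subset G$ be the diagonal $G_n$. Put $\eta_{G'}(g_n,g_{n+1})=\eta(\det g_n)^{n+1}\eta(\det g_{n+1})^n$. For Whittaker functions $W$ and $W'$ with respect to $\psi_N$ and $\psi_N^{-1}$, set
\[
Z(s,W)=\int_{(N\cap H)\backslash H}W(g)|\det g|_E^{s-\frac12}dg,\qquad
\beta(W')=\int_{N'\backslash Q'}W'\eta_{G'},\qquad
B(W,W')=\int_{N\backslash Q}WW'.
\]
Let $\Pi$ be irreducible and generic with exponents in $(-\half,\half)$. For $W$ in its Whittaker model, $Z(s,W)/L(s,\Pi)$ is entire, and at each $s$ it is non-zero for some $W$ (\cite{JPSS}, \cite{Jac09}). Let $Z^\natural(W)$ be the value of $Z(s,W)/\cL(s,\Pi)$ at $s=\half$. If $\Pi$ is unitary, then $B(W,\overline W)$ is an invariant inner product (\cite{Ber}, \cite{Bar}), and we put
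\begin{equation}\label{eq:I}
I^\natural_\Pi(f)=\sum_W\frac{Z^\natural(\Pi(f)W)\,\beta(\overline W)}{B(W,\overline W)},\qquad f\in\cS(G),
\end{equation}
the sum being over an orthogonal basis adapted to the $K$-types.

\subsection{The Jacquet-Rallis comparison}

\pgt{Transfer}\label{S:transfer}
We say that $f\in\cS(G)$ \emph{matches} a family $(f^k)\in\bigoplus_{k\in\cH_n}\cS(U_k)$ if their regular orbital integrals match, as in \cite[\S10.1]{BPCZ}. If $F$ is $p$-adic, every $f$ and every family has a match \cite{Zh1}. If $F$ is Archimedean, those that have a match form dense subspaces on both sides \cite{Xue19}.

By \cite[Theorem 5.4.1]{BP21}, in the form used in \cite[\S10.3]{BPCZ}, there are constants $\kappa(k)\in\CC^\times$ with the following property. Let $\sigma$ be a distinguished irreducible tempered representation of $U_k$, with base change $\Pi$ and normalized form $\alpha^\natural$. Then for matching functions
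\begin{equation}\label{eq:BP}
I^\natural_\Pi(f)=\kappa(k)\,\alpha^\natural[\sigma(f^k)].
\end{equation}
For a global space $h$, the product $\prod_{v\in S}\kappa_v(h_v)$ is $1$ for all large finite sets $S$.

\pgt{The global identity}\label{S:globalid}
Let $F$ be global and let $\Pi$ be a Hermitian Arthur parameter. Let $S$ be a large finite set of places, containing the Archimedean ones, outside which all data are unramified. Let $\cH_n^S$ be the finite set of $k\in\cH_n$ that have a self-dual lattice outside $S$. Let $K^S$ be the corresponding compact subgroup of $U_k(\A^S)$, and $e^S$ its idempotent. Put $\Delta^S_j=\prod_{i=1}^jL^S(i,\eta^i)$.

Suppose that $f_v$ matches $(f_v^k)$ for each $v\in S$, and put $f^k_S=\otimes_{v\in S}f_v^{k_v}$ for $k\in\cH_n^S$. Then
\begin{equation}\label{eq:global}
\sum_{k\in\cH_n^S}\ \sum_{\sigma}\ \sum_{\varphi}\cP_k\bigl(\sigma(f_S^k\otimes e^S)\varphi\bigr)\,\overline{\cP_k(\varphi)}
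=\frac{\cL(\half,\Pi)}{|S_\Pi|\,\Delta_n^S}\prod_{v\in S}I^\natural_{\Pi_v}(f_v).
\end{equation}
Here $\sigma$ runs over the $K^S$-unramified cuspidal representations of $U_k(\A)$ with parameter $\Pi$, and $\varphi$ runs over an orthonormal basis of $\sigma$. By (C1) there are finitely many such $\sigma$.

This is \cite[Proposition 10.1.6.1]{BPCZ}, which has no temperedness hypothesis. Let us check the normalization. That proposition uses the functions $(\Delta_n^S)^2f_S^k\otimes\mathbf 1_{K^S}$, and $\vol(K^S)=(\Delta_n^S\Delta^S_{n+1})^{-1}$. It therefore says that $\Delta_n^S/\Delta_{n+1}^S$ times the left-hand side of \eqref{eq:global} is $|S_\Pi|^{-1}I_\Pi(f)$, where $I_\Pi$ is the global relative character of \cite[\S8.1]{BPCZ}. The three forms that define $I_\Pi$ are Euler products. If we factor the completed $L$-function out of the Rankin-Selberg integral before evaluating it at $\half$, the computation of \cite[\S10.3]{BPCZ} gives $I_\Pi(f)=(\Delta_{n+1}^S)^{-1}\cL(\half,\Pi)\prod_{v\in S}I^\natural_{\Pi_v}(f_v)$.

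\section{Local periods of almost tempered representations}\label{sec:local}

In this section $F$ is local, and we keep the notation of \S\ref{S:packet}.

\subsection{Continuation on the linear group}

\pg
We begin with the left-hand side of \eqref{eq:BP}.

\begin{proposition}\label{prop:linear}
For $f\in\cS(G)$, the function $\la\mapsto I^\natural_{\Pi_\la}(f)$ on $i\RR^d$ extends to a holomorphic function $I^\natural_\la(f)$ on $\Omega$. For each $\la\in\Omega$, the linear form $I^\natural_\la$ is continuous and non-zero. If $\Pi_\la$ is unitary, it equals \eqref{eq:I}.
\end{proposition}

\begin{proof}
Realize $\Pi_\la$ and its contragredient on fixed spaces $Y$ and $Y^\vee$. The Jacquet integrals give maps $W_\la$ and $W_\la^\vee$ onto the Whittaker models for $\psi_N$ and $\psi_N^{-1}$. They are entire in $\la$, and bijective for $\la\in\Omega$ by irreducibility.

We use the standard estimate for these families (\cite[\S2]{BPAs}; see also \cite{JPSS}, \cite{Jac09}). Let $\la$ stay in a compact subset of $\Omega$, and choose $\vartheta<\half$ larger than all the $|\Re\la_i|$ on it. On a factor $\GL_j$ of $G$, for $a=\mathrm{diag}(a_1,\dots,a_j)$ with $a_j=1$, $u$ in the maximal compact subgroup and any $M>0$,
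\[
|W_\la(y)(au)|\leq\nu(y)\,\delta(a)^{1/2}|\det a|^{-\vartheta}\prod_{i<j}(1+|a_i/a_{i+1}|)^{-M}.
\]
Here $\delta$ is the modular character of the Borel subgroup and $\nu$ is a continuous seminorm. In Iwasawa coordinates, the integrands of $\beta$ and $B$ are thus bounded by $|\det a|_F^{1-2\vartheta}$ and $|\det a|_E^{1-2\vartheta}$ respectively, times rapidly decreasing functions of the ratios $a_i/a_{i+1}$. Hence $\beta(W_\la^\vee(y^\vee))$ and $B(W_\la(y),W_\la^\vee(y^\vee))$ converge, and define continuous maps into $\cO(\Omega)$. In the same way, $Z(s,W_\la(y))$ is holomorphic on $\{\Re s>1\}\times\Omega$ and continuous in $y$.

For each $\la\in\Omega$, the quotient $Z(s,W_\la(y))/L(s,\Pi_\la)$ is entire in $s$. By Hartogs' lemma \cite[\S2.2]{Hor}, it is holomorphic on $\CC\times\Omega$. Its Taylor coefficients at $s=2$ are continuous maps $Y\to\cO(\Omega)$, so its value at $s=\half$ is one too, by the Banach-Steinhaus theorem. The same then holds for $Z^\natural(W_\la(y))$.

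For imaginary $\la$, invariance gives $B(W_\la(y),W_\la^\vee(y^\vee))=c(\la)\langle y,y^\vee\rangle$. By continuation this holds on $\Omega$, with $c\in\cO(\Omega)$. The restrictions to $Q$ of the functions in a Whittaker model include all smooth equivariant functions with compact support modulo $N$ (\cite{GK}, \cite{Jac10}, \cite{Kem}). Therefore $c(\la)\neq0$ and $\beta\circ W^\vee_\la\neq0$ for all $\la\in\Omega$. Put
\[
b_\la(y,y^\vee)=c(\la)^{-1}Z^\natural(W_\la(y))\,\beta(W_\la^\vee(y^\vee)),\qquad I^\natural_\la(f)=b_\la[\Pi_\la(f)].
\]
By \S\ref{S:char}, this is holomorphic in $\la$ and continuous in $f$, and it is non-zero because $b_\la\neq0$ and $\Pi_\la$ is irreducible. If $\Pi_\la$ is unitary, the basis dual under $B$ to an orthogonal basis $(W)$ is $(\overline W/B(W,\overline W))$, and we recover \eqref{eq:I}.
\end{proof}

\subsection{Continuation on the unitary groups}

\pg\label{S:flat}
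Each $(k,\tau')\in\mathfrak P$ gives a family of forms $\alpha_\la$, holomorphic near $i\RR^d$. Such a family is either identically zero, or non-zero for almost all $\la\in i\RR^d$. Applying \S\ref{S:localGGP} at a sufficiently general imaginary $\la$, we see that it is non-zero for exactly one pair, which we denote by $(k^\flat,\tau^\flat)$. Let $\sigma^\flat_\la=\Ind(\tau^\flat_\la)$.

\begin{proposition}\label{prop:unitary}
Assertion 1 of Theorem \ref{thm:local} holds for the family $\sigma^\flat_\la$. The resulting form $\alpha^\natural_{\la_0}$ is non-zero, and for matching functions
\begin{equation}\label{eq:identity}
I^\natural_{\la_0}(f)=\kappa(k^\flat)\,\alpha^\natural_{\la_0}[\sigma^\flat_{\la_0}(f^{k^\flat})].
\end{equation}
\end{proposition}

\begin{proof}
Write $U=U_{k^\flat}$ and $J_\la(f')=\alpha^\natural_\la[\sigma^\flat_\la(f')]$ for $f'\in\cS(U)$. By \eqref{eq:BP}, matching functions satisfy
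\begin{equation}\label{eq:family}
I^\natural_\la(f)=\kappa(k^\flat)J_\la(f^{k^\flat})
\end{equation}
for almost all imaginary $\la$, hence for all $\la$ near $i\RR^d$.

\emph{Step 1: $J_\la(f')$ extends holomorphically to $\Omega$ for every $f'$.} By \eqref{eq:family} and Proposition \ref{prop:linear}, this is true when $f'$ belongs to a family that has a match. This settles the $p$-adic case. In the Archimedean case it covers a dense set of $f'$. By Proposition \ref{prop:arch} and \S\ref{S:char}, there is a non-zero polynomial $p$ such that $f'\mapsto p(\la)J_\la(f')$ extends to a continuous map $\cS(U)\to\cO(\Omega)$. For each point of $\Omega$, the functions whose germ at that point is divisible by $p$ form a closed subspace of $\cO(\Omega)$, by the closure of modules theorem \cite[\S6.3]{Hor}. A dense set of $f'$ maps into this subspace, so every $f'$ does.

\emph{Step 2: $K$-finite vectors.} Let $X_0\subset X$ be a finite sum of isotypic components for $K$. Since $\sigma^\flat_{\la_0}$ is irreducible, there are functions $f_1,\dots,f_r$, transforming on both sides under the $K$-types of $X_0$, such that the operators $\sigma^\flat_{\la_0}(f_j)$ form a basis of $\End(X_0)$. The operators $\sigma^\flat_\la(f_j)\in\End(X_0)$ are entire in $\la$. By Cramer's rule, for $x\in X_0$ and $x^\vee\in X_0^\vee$ we can write
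\[
x\otimes x^\vee=\sum_ja_j(\la)\,\sigma^\flat_\la(f_j),
\]
with $a_j$ meromorphic on $\CC^d$ and holomorphic at $\la_0$. Therefore $\alpha^\natural_\la(x,x^\vee)=\sum_ja_j(\la)J_\la(f_j)$ is meromorphic on $\Omega$ and holomorphic at $\la_0$.

\emph{Step 3: smooth vectors.} Only the Archimedean case remains. By Proposition \ref{prop:arch}, $p(\la)\alpha^\natural_\la$ is a continuous map $X\times X^\vee\to\cO(\Omega)$. Step 2 and the closure theorem show that all its values are divisible by $p$ at $\la_0$. If $\partial$ is a partial derivative of least order with $\partial p(\la_0)\neq0$, then $\alpha^\natural_{\la_0}=\partial(p\alpha^\natural)(\la_0)/\partial p(\la_0)$. So $\alpha^\natural_{\la_0}$ is continuous.

\emph{Step 4: conclusion.} We have $J_{\la_0}(f')=\alpha^\natural_{\la_0}[\sigma^\flat_{\la_0}(f')]$. Indeed, this follows by continuation when $f'$ is $K$-finite, as the sum is then finite, and both sides are continuous in $f'$. Thus \eqref{eq:family} gives \eqref{eq:identity}. The distribution $J_\la$ is invariant on both sides under $U'_{k^\flat}$ for imaginary $\la$, hence for $\la=\la_0$. By the density theorem, $\alpha^\natural_{\la_0}$ is invariant in each variable. Finally, $I^\natural_{\la_0}$ is continuous and non-zero, so it is non-zero on some $f$ that has a match. By \eqref{eq:identity}, $\alpha^\natural_{\la_0}\neq0$.
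\end{proof}

The form $\alpha^\natural_{\la_0}$ is determined by $J_{\la_0}$, so it does not depend on the choice of $K$.

\pgt{Proof of Theorem \ref{thm:local}}
If $(h,\tau)=(k^\flat,\tau^\flat)$, both assertions follow from Proposition \ref{prop:unitary}; in particular $\sigma^\flat_{\la_0}$ is distinguished. Otherwise $\alpha_\la$ is identically zero. In that case $\sigma_{\la_0}$ is a member of the packet different from $\sigma^\flat_{\la_0}$, so it is not distinguished, by \S\ref{S:localGGP}. \qed

\section{An invariant form coming from a reducible theta lift}\label{sec:theta}

\subsection{Notation and recollections}

\pg\label{S:weil}
Let $n\geq4$ and $m=n-2$. From now on $V$ denotes a Hermitian space, $W$ a skew-Hermitian space, $\HH$ a hyperbolic plane of either kind, and $L$ the line $h_0$. Locally or globally, fix a non-trivial additive character and a unitary character $\mu$ of $E^\times$, or of $\A_E^\times/E^\times$, that extends $\eta$. Put $\chi=\mu^m$.

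We follow the conventions of \cite[\S4]{GI} for the Weil representation $\omega_{V,W}$ of $U(V)\times U(W)$. The splitting character attached to $L$ is $\mu$, and the one attached to $V\oplus L$ is $\chi\mu$. All the other spaces between which we lift have dimension congruent to $m$ modulo $2$, and their splitting character is $\chi$. Let $\omega_W$ be the restriction of $\omega_{L,W}$ to $U(W)$. As representations of $U(V)\times U(W)$,
\begin{equation}\label{eq:seesaw}
\omega_{V\oplus L,W}=\omega_{V,W}\otimes\omega_W .
\end{equation}
The maximal $\pi$-isotypic quotient of $\omega_{V,W}$ is written $\pi\otimes\Theta_V(\pi)$. By Howe duality (\cite{Howe}, \cite{Wal}, \cite{Min}, \cite{GT}), if $\Theta_V(\pi)$ is non-zero then it has a unique irreducible quotient $\theta_V(\pi)$. Lifts in the other direction are written $\Theta_W$ and $\theta_W$.

\pgt{Theta correspondence}
In the rest of this section $E/F$ is a quadratic extension of $p$-adic fields, and $|\cdot|=|\cdot|_E$. Unitary groups have compact centre, so their supercuspidal representations are projective and injective. We use three facts.
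\begin{enumerate}
\item[(T1)] The full lift of an irreducible supercuspidal representation is irreducible or zero, and its first non-zero lift in a Witt tower is supercuspidal (\cite{Kud}, \cite[Chapter 3]{MVW}).
\item[(T2)] The dimensions in which an irreducible representation of $U(W)$ first occurs, in the two Witt towers of a given parity, add up to $2\dim W+2$ \cite{SZ}.
\item[(T3)] Let $W=W_0\oplus\HH$. The normalized Jacquet module of $\omega_{V,W}$ for the Levi subgroup $E^\times\times U(W_0)$ has the quotient $\chi|\cdot|^{(\dim V-\dim W+1)/2}\otimes\omega_{V,W_0}$. If $V=V_1\oplus\HH$, the kernel of the quotient map is parabolically induced to $U(V)$ from $C_c^\infty(E^\times)\otimes\omega_{V_1,W_0}$, where both copies of $E^\times$ act by translations twisted by characters \cite{Kud}.
\end{enumerate}

\pgt{Discrete series}
Call a parameter \emph{elementary} if it is a sum of distinct characters of $E^\times$ that restrict to $\eta^{m-1}$ on $F^\times$. Let $S_2$ be the two-dimensional representation of the Deligne $\mathrm{SL}_2$. We need the following special cases of the classification of discrete series (\cite{MT}, \cite{Moe07}, \cite{Moe14}).
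\begin{enumerate}
\item[(D1)] The packet of an elementary parameter of dimension $m$ or $m-2$ consists of supercuspidal representations.
\item[(D2)] Let $\rho$ have an elementary parameter $\phi$ of dimension $m-2$. For real $s>0$, the induced representation $\chi|\cdot|^s\rtimes\rho$ is reducible only at $s=\half$. Its square-integrable constituent at that point has parameter $\phi\oplus\chi S_2$.
\item[(D3)] A member of the packet of $\phi\oplus\chi S_2$ is supercuspidal if its character of the component group takes the value $-1$ on the summand $\chi S_2$. The same holds with $\chi^{-1}$ in place of $\chi$.
\end{enumerate}

\pgt{Fourier-Jacobi models}\label{S:FJ}
Let $\phi_0,\phi_1$ be tempered parameters for unitary groups in $m$ variables. By the main theorem of \cite{GI}, there is exactly one triple $(W,\pi_0,\pi_1)$, with $\pi_i$ a representation of $U(W)$ of parameter $\phi_i$, such that
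\[
\Hom_{U(W)}(\pi_1\otimes\omega_W,\pi_0)\neq0 .
\]
When $\phi_1$ is discrete, the character attached to $\pi_1^\vee$ takes the value $\epsilon(\half,\xi\otimes\phi_0\otimes\mu^{-1},\psi^E)$ on an irreducible summand $\xi$ of $\phi_1^\vee$. Here $\psi^E$ is a suitable character of $E/F$.

\subsection{The local construction}

\pg
Assertions 2 and 3 of the next proposition are the source of the counterexample.

\begin{proposition}\label{prop:theta}
There are skew-Hermitian spaces $W,W'$ of dimension $m$, Hermitian spaces $V,V'$ of dimension $n$, and irreducible representations $\pi_0,\pi_1$ of $U(W)$ and $\pi'_0,\pi'_1$ of $U(W')$, with the following properties.
\begin{enumerate}
\item For $i=0,1$, the representations $\pi_i$ and $\pi'_i$ have the same parameter. The representations $\pi_0,\pi'_0,\pi'_1$ are supercuspidal, and $\pi_1$ is square-integrable.
\item $\Hom_{U(W')}(\pi'_1\otimes\omega_{W'},\pi'_0)\neq0$, but $\Hom_{U(W)}(\pi_1\otimes\omega_W,\pi_0)=0$.
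\item The lifts $\theta_{V'}(\pi'_1)$, $\theta_V(\pi_1)$ and $\theta_{V\oplus L}(\pi_0)$ are non-zero, and
\[
\Hom_{U(V)}\bigl(\theta_{V\oplus L}(\pi_0),\theta_V(\pi_1)\bigr)\neq0 .
\]
\item For $(\omega,\pi)=(\omega_{V,W},\pi_1)$ and for $(\omega,\pi)=(\omega_{V\oplus L,W},\pi_0)$, there are matrix coefficients $c_\omega$ and $c_\pi$ with $\int_{U(W)}c_\omega\overline{c_\pi}\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose elementary parameters $\phi$ and $\phi_0$, of dimensions $m-2$ and $m$, such that $\phi_0$ contains $\chi\mu$.

\emph{Step 1: $W$ and $\pi_0$.} For a general imaginary $s_0$, the packet of $\phi\oplus\chi|\cdot|^{s_0}\oplus\chi|\cdot|^{-s_0}$ consists of the representations $\chi|\cdot|^{s_0}\rtimes\rho$, with $\rho$ of parameter $\phi$. By \S\ref{S:FJ} there are $W=W_0\oplus\HH$, such a representation $\rho$ of $U(W_0)$, and a representation $\pi_0$ of $U(W)$ of parameter $\phi_0$, for which
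\begin{equation}\label{eq:FJs}
\Hom_{U(W)}(I(s)\otimes\omega_W,\pi_0)\neq0,\qquad\text{where } I(s)=\chi|\cdot|^s\rtimes\rho,
\end{equation}
holds at $s=s_0$. Both $\rho$ and $\pi_0$ are supercuspidal by (D1).

We claim that \eqref{eq:FJs} also holds at $s=-\half$. In the compact picture for $I(s)$, consider
\[
\int_{U(W)}\langle I(s)(g)x,x^\vee\rangle\,\langle\omega_W(g)y,y^\vee\rangle\,\langle\pi_0^\vee(g)z^\vee,z\rangle\,dg .
\]
The last factor has compact support, so the integral is entire in $s$. It is an invariant form in $(x,y,z^\vee)$. Since $\pi_0$ embeds in $I(s_0)\otimes\omega_W$, Schur orthogonality lets us fix $x^\vee,y^\vee,z$ so that this form is non-zero at $s_0$. Divide it by the largest power of $s+\half$ that divides all its values, and set $s=-\half$. The result is a non-zero invariant form, which proves the claim.

\emph{Step 2: $\pi_1$.} By (T2), the representation $\rho$ first occurs, in the two towers of the parity of $m$, on spaces whose dimensions add up to $2m-2$. By parity these dimensions differ. Call the smaller space $V_-$ and the larger $V_+$, and let $\rho_\pm$ be the supercuspidal lifts of $\rho$ to them. Put $s_\pm=(\dim V_\pm-m+1)/2$, so that $s_+=-s_->0$.

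By (T3) and Frobenius reciprocity, there are non-zero maps $\omega_{V_\pm,W}\to\rho_\pm\otimes I(s_\pm)$. By (T1), $\pi_\pm=\Theta_W(\rho_\pm)$ is therefore an irreducible subrepresentation of $I(s_\pm)$. We have $\pi_+\not\simeq\pi_-$ by (T2), since $2m-2<2m+2$. As $I(s_+)$ and $I(s_-)$ have the same constituents, they are reducible. Now (D2) gives
\[
s_\pm=\pm\half,\qquad \dim V_-=m-2,\qquad \dim V_+=m .
\]
The Jacquet module of $I(-\half)$ has exactly two constituents, $\chi|\cdot|^{\pm1/2}\otimes\rho$. Hence $I(-\half)$ has length two, and the Jacquet module of $\pi_\pm$ is $\chi|\cdot|^{\pm1/2}\otimes\rho$. In particular $\pi_+$ does not embed in $I(-\half)$, and we have a non-split exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow\pi_-\longrightarrow I(-\half)\longrightarrow\pi_+\longrightarrow0 .
\end{equation}
Put $\pi_1=\pi_+$. It is not supercuspidal. It is square-integrable by Casselman's criterion, and its parameter is $\phi_1=\phi\oplus\chi S_2$ by (D2).

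\emph{Step 3: the invariant form.} Put $V=V_+\oplus\HH$. On the quotient in (T3), the group $E^\times$ now acts by $\chi|\cdot|^{3/2}$, which differs from $\chi|\cdot|^{-1/2}$. So the Jacquet module of $\omega_{V,W}$ and the kernel in (T3) have the same $\chi|\cdot|^{-1/2}$-coinvariants. It follows that the Jacquet module has a quotient $\chi|\cdot|^{-1/2}\otimes\rho\otimes(\xi\rtimes\rho_+)$ for some character $\xi$ of $E^\times$. Let $\varsigma$ be an irreducible quotient of $\xi\rtimes\rho_+$. By Frobenius reciprocity we obtain a non-zero map
\begin{equation}\label{eq:onto}
\omega_{V,W}\longrightarrow\varsigma\otimes I(-\half).
\end{equation}
By \eqref{eq:ext}, its image is either $\varsigma\otimes\pi_-$ or the whole target. The representation $\pi_-$ occurs in dimension $m-2$ in the tower of $V_-$. By (T2) it cannot occur below dimension $m+4$ in the tower of $V$. Since $\dim V=m+2$, the map \eqref{eq:onto} is surjective.

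In particular $\varsigma=\theta_V(\pi_1)$. Combining \eqref{eq:seesaw}, \eqref{eq:onto} and Step 1, we get surjections
\[
\omega_{V\oplus L,W}\longrightarrow\varsigma\otimes I(-\half)\otimes\omega_W\longrightarrow\varsigma\otimes\pi_0 .
\]
Thus $\Hom_{U(V)}(\Theta_{V\oplus L}(\pi_0),\varsigma)\neq0$. As $\pi_0$ is supercuspidal, $\Theta_{V\oplus L}(\pi_0)=\theta_{V\oplus L}(\pi_0)$ by (T1).

\emph{Step 4: the primed data.} Let $(W',\pi'_0,\pi'_1)$ be the triple attached to $(\phi_0,\phi_1)$ in \S\ref{S:FJ}. The character of $(\pi'_1)^\vee$ on the summand $\chi^{-1}S_2$ is $\prod_\nu\epsilon(\half,\nu\otimes S_2,\psi^E)$, where $\nu$ runs over the summands of $\phi_0\otimes(\chi\mu)^{-1}$. These are distinct characters of $E^\times/F^\times$, and one of them is trivial. For each of them $\epsilon(\half,\nu,\psi^E)^2=1$. Hence $\epsilon(\half,\nu\otimes S_2,\psi^E)$ equals $1$ if $\nu$ is ramified, and $-\nu(\varpi_E)$ if $\nu$ is unramified, where $\varpi_E$ is a uniformizer. In the second case $\nu(\varpi_E)=\pm1$. So the factor is $-1$ exactly when $\nu=1$, and the product is $-1$.

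By (D3), $\pi'_1$ is supercuspidal, and so is $\pi'_0$ by (D1). Since $\pi_1$ is not supercuspidal, the triples $(W,\pi_0,\pi_1)$ and $(W',\pi'_0,\pi'_1)$ differ. The uniqueness in \S\ref{S:FJ} gives assertion 2. By (T2), $\pi'_1$ occurs in dimension at most $m$ in one of the towers, hence also for the space $V'$ of dimension $m+2$ in that tower. This completes assertions 1 to 3.

\emph{Step 5: matrix coefficients.} The supercuspidal representation $\pi_0$ embeds in $\omega_{V\oplus L,W}$, so for this pair we may take $c_\omega=c_\pi$. Since $\rho_+$ is supercuspidal, $\rho_+\otimes\pi_1$ is a direct summand of $\omega_{V_+,W}$. A non-zero coefficient $c$ of $\pi_1$ is therefore a coefficient of $\omega_{V_+,W}$. As a representation of $U(W)$ we have $\omega_{V,W}=\omega_{V_+,W}\otimes C_c^\infty(W)$, with the linear action on the second factor. For a lattice $\Lambda\subset W$, the function $c(g)\vol(g\Lambda\cap\Lambda)$ is thus a coefficient of $\omega_{V,W}$. Its integral against $\overline c$ is finite and positive.
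\end{proof}

\section{Proofs of the global theorems}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:II}}

\pg
Let $\sigma$ and $\varphi$ be as in the theorem. At almost every place, $\sigma_v$ lies in a family $\sigma_\la$ of unramified principal series. By \cite[Theorem 2.12]{Har}, the spherical vectors satisfy $\alpha^\natural_\la(x,x^\vee)=\vol(U'_h(\cO_v))\langle x,x^\vee\rangle$ for imaginary $\la$. The same holds at $\la_0$ by continuation, which is the last assertion of the theorem.

Choose $S$ as in \S\ref{S:globalid}, so large that $h\in\cH_n^S$, that $\varphi$ is fixed by $K^S$, that the above computation applies outside $S$, and that $\prod_{v\in S}\kappa_v(h_v)=1$. The formula does not depend on how the Tamagawa measure is factored, so we may use the measures of \cite[\S2.3]{BPCZ} at the places in $S$. The factors outside $S$ then have product $(\Delta_n^S)^{-1}$. We must show that
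\begin{equation}\label{eq:goal}
\frac{|\cP_h(\varphi)|^2}{(\varphi,\varphi)_{\rm Pet}}=\frac{\cL(\half,\Pi)}{|S_\Pi|\,\Delta_n^S}\prod_{v\in S}\frac{\cP^\natural_{h,\sigma_v}(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v}.
\end{equation}
By continuity we may assume that each $\varphi_v$ is $K_v$-finite.

\pg
For $v\in S$, let $\sigma_v^\flat$ be the distinguished member of the packet of $\sigma_v$. It is a representation of $U_{k_v^\flat}(F_v)$; let $\alpha_v^\natural$ be its normalized form. As $\Pi_v$ is unitary, Propositions \ref{prop:linear} and \ref{prop:unitary} show that the right-hand side of \eqref{eq:global} equals
\begin{equation}\label{eq:rhs}
\frac{\cL(\half,\Pi)}{|S_\Pi|\,\Delta_n^S}\prod_{v\in S}\kappa_v(k^\flat_v)\,\alpha^\natural_v[\sigma_v^\flat(f_v^{k_v^\flat})].
\end{equation}
Both \eqref{eq:rhs} and the left-hand side of \eqref{eq:global} are continuous and multilinear in the families $(f_v^k)_k$, $v\in S$. By \S\ref{S:transfer}, they are equal for all families.

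Take $f_v^k=0$ for $k\neq h_v$. Choose $f_v^{h_v}$ to act on $\sigma_v$ as the orthogonal projection onto $\CC\varphi_v$, and as zero on the other representations of $U_h(F_v)$ in the packet. By the Hasse principle, only $k=h$ contributes to \eqref{eq:global}. A packet has at most one spherical member, so by (C1) only $\sigma$ contributes. The left-hand side of \eqref{eq:global} is therefore that of \eqref{eq:goal}.

If $(h_v,\sigma_v)=(k_v^\flat,\sigma_v^\flat)$ for all $v\in S$, then \eqref{eq:rhs} is the right-hand side of \eqref{eq:goal}. Otherwise \eqref{eq:rhs} is zero by our choice of functions, and the right-hand side of \eqref{eq:goal} is zero by Theorem \ref{thm:local}. This proves Theorem \ref{thm:II}. \qed

\subsection{Global theta lifts for definite groups}

\pg
From now on $F$ is totally real and $E$ is totally imaginary. All Hermitian spaces are totally positive definite, and all skew-Hermitian spaces are totally definite of dimension $m$. We use vectors that are finite under the compact Archimedean groups, and Fock vectors in the Weil representation. The spaces of automorphic forms are then semisimple.

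For $\Phi\in\omega_{V,W}$, let $\theta(u,g;\Phi)$ be the theta kernel on $[U(V)]\times[U(W)]$. The lift $\theta_V(\pi)$ of an automorphic representation $\pi$ of $U(W)$ is spanned by the functions
\[
\theta(f,\Phi)(u)=\int_{[U(W)]}\theta(u,g;\Phi)\overline{f(g)}\,dg,\qquad f\in\pi .
\]
Lifts in the other direction are defined in the same way. By semisimplicity and Howe duality, a non-zero lift is irreducible and isomorphic to $\otimes'_v\theta_{V_v}(\pi_v)$. We write $\theta(g;\Phi')$ for the theta function of $\Phi'\in\omega_W$. The Fourier-Jacobi period of a pair $(\pi_0,\pi_1)$ is
\[
\int_{[U(W)]}f_1(g)\,\theta(g;\Phi')\,\overline{f_0(g)}\,dg,\qquad f_i\in\pi_i,\ \Phi'\in\omega_W .
\]

\begin{lemma}\label{lem:seesaw}
Suppose that $\pi_1$ has a generic parameter and that $\theta_V(\pi_1)\neq0$. Then $\cP_V$ is non-zero on $\overline{\theta_V(\pi_1)}\boxtimes\theta_{V\oplus L}(\pi_0)$ if and only if the Fourier-Jacobi period of $(\pi_0,\pi_1)$ is non-zero.
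\end{lemma}

\begin{proof}
For $\varphi\in\theta_V(\pi_1)$, the identity \eqref{eq:seesaw} and Fubini's theorem give
\[
\int_{[U(V)]}\overline{\varphi(u)}\,\theta(f_0,\Phi\otimes\Phi')(u)\,du=\int_{[U(W)]}\theta(\varphi,\Phi)(g)\,\theta(g;\Phi')\,\overline{f_0(g)}\,dg .
\]
The functions $\theta(\varphi,\Phi)$ span $\theta_W(\theta_V(\pi_1))$. This space is not orthogonal to $\pi_1$, so it is non-zero, irreducible and isomorphic to $\pi_1$. By (C1) it equals $\pi_1$.
\end{proof}

\pgt{Globalization}
The next lemma is a variant of the Burger-Sarnak principle, in the form used by Prasad \cite{Pra}. Consider one of the following equivariant maps $T$ from a representation $Y$ of $U(W)(\A)$ to automorphic forms:
\begin{enumerate}
\item[(i)] $Y=\omega_{V,W}$ and $T(\Phi)=\theta(1,\cdot\,;\Phi)$;
\item[(ii)] $Y=\pi\otimes\omega_W$, with $\pi$ automorphic, and $T(f\otimes\Phi')=f\cdot\theta(\cdot\,;\Phi')$.
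\end{enumerate}

\begin{lemma}\label{lem:glob}
Let $S$ be a finite set of finite places, and write $Y=Y_S\otimes Y^S$. Let $\tau$ be an irreducible supercuspidal subquotient of $Y_S$. Then $T(Y)$ contains an irreducible automorphic representation whose component at $S$ is an unramified twist of $\tau$.
\end{lemma}

\begin{proof}
We first show that for each non-zero $y\in Y_S$ there is $y^S\in Y^S$ with $T(y\otimes y^S)(1)\neq0$.

In case (i), use a Schr\"odinger model. Then $T(\Phi)(1)$ is the sum of $\Phi$ over the rational points of a vector space. By weak approximation, $y$ is non-zero at some rational point. Take a factorizable $y^S$ that is non-zero at this point, and shrink its support around the point at one finite place. By dominated convergence the sum tends to its term at that point, which is non-zero.

In case (ii), write $y=\sum_ix_i\otimes\Phi_i$ with the $x_i\in\pi_S$ linearly independent and $\Phi_1\neq0$. By the previous argument, there is $\Phi^S$ such that $x=\sum_i\theta(1;\Phi_i\otimes\Phi^S)x_i$ is non-zero. Since $U(W)(F)U(W)(\A^S)$ is dense in $U(W)(\A)$, there is $x^S\in\pi^S$ with $(x\otimes x^S)(1)\neq0$. Take $y^S=x^S\otimes\Phi^S$.

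Now let $Y_\tau\neq0$ be the summand of $Y_S$ in the Bernstein component of $\tau$. The space $T(Y_\tau\otimes Y^S)$ is non-zero, and any of its irreducible subrepresentations has the required property.
\end{proof}

At a non-split place $U(W)$ has no non-trivial unramified character, so no twist occurs there.

\pgt{The Rallis inner product formula}\label{S:Rallis}
Let $\dim V>m$ and $s_0=(\dim V-m)/2$. By the Siegel-Weil formula for anisotropic spaces (\cite{Weil}, \cite{Ich}), the inner product of two lifts $\theta(f,\Phi)$ and $\theta(f',\Phi')$ is a non-zero constant times $D(s_0)$, where $D(s)$ is the doubling zeta integral attached to the data. The function $D$ is meromorphic, and holomorphic at $s_0$. For factorizable data and large $\Re s$, it is a product of local integrals $D_v(s)$, each of which is meromorphic. If $v$ is finite and $\pi_v$ is square-integrable, then $D_v$ is holomorphic at $s_0$, and $D_v(s_0)$ is the integral $\int c_\omega\overline{c_\pi}$ of the matrix coefficients given by the local data. See also \cite{Yam}.

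\subsection{Proof of Theorem \ref{thm:counter}}

\pgt{The spaces}
Fix global characters as in \S\ref{S:weil}. Apply Proposition \ref{prop:theta} at five finite places that do not split in $E$. At each of them, record whether $W_v\simeq W'_v$ and whether $V_v\simeq V'_v$. Two of the places, say $v_1$ and $v_2$, give the same answers.

Choose global definite spaces $W'$ and $V'$ with localizations $W'_v$ and $V'_v$ at $v_1$ and $v_2$. At a finite non-split place there are two spaces of each positive dimension, and exchanging them at two places preserves the product formula for discriminants. So there are also global definite spaces $W$ and $V$ that have localizations $W_v$ and $V_v$ at $v_1,v_2$, and that agree with $W'$ and $V'$ at all other places.

\pgt{The representation $\sigma'$}
Let $S$ consist of $v_1$, $v_2$ and two split finite places. At a split place $v$, the representation $\omega_{V',W'}$ is a twist of the space of Schwartz functions on $m\times n$ matrices. It contains the regular representation of $\GL_m(F_v)$, so every supercuspidal representation is a subquotient. At $v_1$ and $v_2$, it has the quotient $\pi'_{1,v}$. Case (i) of Lemma \ref{lem:glob} gives an automorphic representation $\pi'_1$ of $U(W')$ such that $\theta_{V'}(\pi'_1)\neq0$. It is supercuspidal on $S$, and its components at $v_1,v_2$ are the prescribed ones.

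At a split place $v\in S$, every supercuspidal representation of $\GL_m(F_v)$ is a quotient of $\pi'_{1,v}\otimes\omega_{W'_v}$, by the theory of Rankin-Selberg integrals for $\GL_m\times\GL_m$ \cite{JPSS}. At $v_1$ and $v_2$, this tensor product has the quotient $\pi'_{0,v}$. Case (ii) of Lemma \ref{lem:glob} gives an automorphic representation $\pi'_0$ such that the Fourier-Jacobi period of $(\pi'_0,\pi'_1)$ is non-zero. It too is supercuspidal on $S$, with the prescribed components at $v_1,v_2$.

By (C3), $\pi'_0$ and $\pi'_1$ have cuspidal parameters $\Pi^{(0)}$ and $\Pi^{(1)}$. Put $h'=V'$ and
\[
\sigma'=\overline{\theta_{V'}(\pi'_1)}\boxtimes\theta_{V'\oplus L}(\pi'_0).
\]
By Lemma \ref{lem:seesaw}, $\cP_{h'}$ is non-zero on $\sigma'$. In particular $\sigma'$ is non-zero and is distinguished at every place.

\pgt{The representation $\sigma$}
For $i=0,1$, let $\pi_i$ be the representation of $U(W)(\A)$ obtained from $\pi'_i$ by putting $\pi_{i,v}$ in place of $\pi'_{i,v}$ at $v_1$ and $v_2$. The local parameters are unchanged, so $\pi_i$ is automorphic by (C2).

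We claim that $\theta_V(\pi_1)\neq0$. Since $\theta_{V'}(\pi'_1)\neq0$, there are factorizable data whose doubling integral $D'(s)$ is non-zero at $s_0$. Write $D'=D'_{v_1}D'_{v_2}D^\circ$. The first two factors are holomorphic at $s_0$, so the meromorphic function $D^\circ$ does not vanish there. Keep the same data away from $v_1,v_2$, and at these two places use the data of Proposition \ref{prop:theta}, assertion 4. We get a doubling integral $D=D_{v_1}D_{v_2}D^\circ$ for $\pi_1$, with $D_{v_1}(s_0)D_{v_2}(s_0)\neq0$. Hence $D(s_0)\neq0$, and the claim follows from \S\ref{S:Rallis}. The same argument gives $\theta_{V\oplus L}(\pi_0)\neq0$.

Put $h=V$ and
\[
\sigma=\overline{\theta_V(\pi_1)}\boxtimes\theta_{V\oplus L}(\pi_0).
\]
This is an irreducible automorphic representation of the anisotropic group $U_h$, so it is cuspidal. For $v\neq v_1,v_2$ we have $\sigma_v\simeq\sigma'_v$, and $\sigma_v$ is distinguished. At $v_1$ and $v_2$ it is distinguished by assertion 3 of Proposition \ref{prop:theta}. On the other hand, assertion 2 of that proposition at $v_1$ forces the Fourier-Jacobi period of $(\pi_0,\pi_1)$ to vanish. By Lemma \ref{lem:seesaw}, $\cP_h$ vanishes on $\sigma$. This proves assertions 2 and 3 of the theorem.

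\pgt{The parameter}
Put $A=\Pi^{(0)}\otimes(\chi\mu)^{-1}$ and $B=(\Pi^{(1)})^\vee\otimes\chi$. These are conjugate self-dual cuspidal representations of $G_m(\A)$, and the poles at $s=1$ occur in $L(s,A,\As^+)$ and $L(s,B,\As^-)$. By the unramified theta correspondence, $\sigma$ and $\sigma'$ both have the parameter
\[
\Psi_{n+1}=\chi\otimes(A\boxplus[3]),\qquad \Psi_n=\chi^{-1}\otimes(B\boxplus[2]).
\]
It is relevant: $\chi[3]$ is paired with $\chi[2]$, and the two cuspidal terms are paired with zero.

The characters $\chi^{\pm1}$ restrict to $\eta^n$ on $\A^\times$, so
\[
L(s,\Psi,\As')=L(s,A\boxplus[3],\As^-)\,L(s,B\boxplus[2],\As^+).
\]
We also have
\[
[3]\otimes[2]=[4]\oplus[2],\qquad \As^-[3]=\eta[5]\oplus[3]\oplus\eta[1],\qquad \As^+[2]=[3]\oplus\eta[1].
\]
Expanding, and using $\zeta_E(s)=\zeta_F(s)L(s,\eta)$, we find
\[
R(s,\Psi)=\frac{L(s+\half,A\times B)\,L(s-\half,B)}{L(s+2,A)\,L(s+1,A,\As^-)\,L(s+1,B,\As^+)}\cdot\frac{\zeta_F(s-1)\,L(s,\eta)}{\zeta_F(s+2)\,L(s+1,\eta)\,L(s+3,\eta)} .
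\]
The two Asai $L$-functions here have no pole at $1$, and they do not vanish there \cite{Sha}. The standard and abelian factors are finite and non-zero at $s=0$, by their functional equations and their non-vanishing on $\Re s\geq1$.

There remains the entire function $L(s+\half,A\times B)$. By \cite[Theorem 1.1 of part I]{BLX}, a non-zero Fourier-Jacobi period for a pair with generic parameters implies that the associated central value is non-zero. For $(\pi'_0,\pi'_1)$ this says that
\[
L(\half,A\times B)=L\bigl(\half,\Pi^{(0)}\times(\Pi^{(1)})^\vee\otimes\mu^{-1}\bigr)\neq0 .
\]
This proves assertion 1, and with it Theorem \ref{thm:counter}. \qed

\appendix
\section{Meromorphic continuation at Archimedean places}\label{app}
\setcounter{paragr}{0}
\renewcommand{\theparagr}{\thesection.\arabic{paragr}}

\pg
Let $F$ be Archimedean. We keep the notation of \S\ref{S:local}, and regard $U=U_h$ and $U'=U'_h$ as real Lie groups. The argument below is an integration by parts, based on the differential equations that govern the asymptotics of matrix coefficients (compare \cite{CM}).

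\begin{proposition}\label{prop:arch}
There is a non-zero polynomial $p$ on $\CC^d$ such that $p(\la)\alpha_\la(x,x^\vee)$ extends holomorphically to $\Omega$ for all $x,x^\vee$, and the resulting map $X\times X^\vee\to\cO(\Omega)$ is continuous.
\end{proposition}

\pgt{Reduction to Laplace transforms}
Choose compatible Cartan decompositions of $U'$ and $U$, with maximal compact subgroups $K'\subset K$ and split Cartan subspaces $\mathfrak a'\subset\mathfrak a$. Let $\mathfrak a'_+$ be a closed Weyl chamber for $U'$, and $\rho'$ the half sum of the positive roots. Then
\[
\alpha_\la(x,x^\vee)=\int_{K'\times K'}\int_{\mathfrak a'_+}\langle\sigma_\la(e^Y)k_1x,k_2x^\vee\rangle\,j(Y)\,dY\,dk_1\,dk_2 ,
\]
where $j$ is a finite linear combination of functions $e^{\gamma(Y)}$, with $\gamma$ linear and $\gamma\leq2\rho'$ on $\mathfrak a'_+$. Let $\Xi$ be the Harish-Chandra function of $U$. There are continuous seminorms $\nu,\nu^\vee$ and constants $C,\varepsilon>0$ such that, on $\mathfrak a'_+$,
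\begin{equation}\label{eq:bounds}
|\langle\sigma_\la(e^Y)x,x^\vee\rangle|\leq\nu(x)\nu^\vee(x^\vee)\,\Xi(e^Y)\,e^{C\|\Re\la\|\|Y\|},\qquad
\Xi(e^Y)e^{2\rho'(Y)}\ll e^{-\varepsilon\|Y\|}.
\end{equation}
The first bound follows by induction from the bound for smooth coefficients of $\tau$ \cite{Sun}. The second is the estimate behind \cite[Proposition 2.1]{Har}.

Cut $\mathfrak a'_+$ into finitely many simplicial cones on each of which no root of $\mathfrak a$ in $\mathfrak u=\mathrm{Lie}(U)$ changes sign. Fix one of them, with generators $Y_1,\dots,Y_r$. For $I\subset\{1,\dots,r\}$ and $t\in\RR_{\geq0}^I$, put $Y(t)=\sum_{i\in I}t_iY_i$ and
\[
M_I(\la,z;x,x^\vee)=\int_{\RR_{\geq0}^I}e^{-\sum_{i\in I}z_it_i}\,\langle\sigma_\la(e^{Y(t)})x,x^\vee\rangle\,dt .
\]
This converges for $\la\in\Omega$ when all the $\Re z_i$ are large. The action of $K'$ does not depend on $\la$. It is therefore enough to prove the proposition for each function $M_{\{1,\dots,r\}}(\la,z^0;x,x^\vee)$ with $z^0_i=-\gamma(Y_i)$.

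\pgt{Continuation in all the variables}
For $R\in\RR^I$, let $D_R$ be the domain $\{\Re z_i>R_i,\ i\in I\}$. Say that $M_I$ is \emph{good on} $D_R$ if, for some non-zero polynomial $q(\la,z)$, the product $qM_I$ extends to a continuous bilinear map $X\times X^\vee\to\cO(\Omega\times D_R)$. The enveloping algebra $\mathcal U(\mathfrak u)$ acts on $X$ and $X^\vee$ by continuous operators that are polynomial in $\la$. Applying such operators to $x$ and $x^\vee$ thus preserves goodness.

\begin{lemma}
Each $M_I$ is good on every $D_R$.
\end{lemma}

\begin{proof}
We use induction on $|I|$, the case $I=\emptyset$ being trivial. Fix $i\in I$, and write $\mathfrak u=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$ according to the signs of the eigenvalues of $\mathrm{ad}\,Y_i$. The Harish-Chandra homomorphism $\iota$, from the centre of $\mathcal U(\mathfrak u)$ to that of $\mathcal U(\mathfrak l)$, satisfies $c-\iota(c)\in\mathfrak n^-\mathcal U(\mathfrak u)$. Its target is integral over its image and contains $Y_i$. So there is a relation
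\[
Y_i^e+\sum_{l<e}c_lY_i^l=\sum_jN_ju_j ,
\]
where the $c_l$ are central, $u_j\in\mathcal U(\mathfrak u)$, and $N_j$ is a root vector for a root $\beta_j$ with $\beta_j(Y_i)<0$. By the choice of the cone, the vector $w_j=(-\beta_j(Y_l))_{l\in I}$ has non-negative entries, and its $i$-th entry is positive.

On $\sigma_\la$, the left-hand side acts as $b(\la,Y_i)$, where $b(\la,T)$ is a polynomial that is monic in $T$. Moving $N_j$ across $e^{Y(t)}$ gives
\[
b(\la,\partial/\partial t_i)\,\langle\sigma_\la(e^{Y(t)})x,x^\vee\rangle=-\sum_je^{\beta_j(Y(t))}\langle\sigma_\la(e^{Y(t)})u_jx,N_jx^\vee\rangle .
\]
Integrating by parts, we obtain for large $\Re z$
\[
b(\la,z_i)\,M_I(\la,z;x,x^\vee)=\sum_{l<e}q_l(\la,z_i)\,M_{I\setminus\{i\}}(\la,z;Y_i^lx,x^\vee)-\sum_jM_I(\la,z+w_j;u_jx,N_jx^\vee),
\]
with polynomials $q_l$. The first sum is good everywhere by induction. Hence, if $M_I$ is good on $D_R$, it remains good when $R_i$ is lowered by a fixed positive amount. Since $M_I$ is good for large $R$, repeating this for all $i$ proves the lemma.
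\end{proof}

\pgt{End of the proof of Proposition \ref{prop:arch}}
Let $M=M_{\{1,\dots,r\}}$. Choose $R$ with $z^0\in D_R$, and a polynomial $q$ as above. By \eqref{eq:bounds}, for some $\varepsilon'>0$ the integral $M$ converges on the connected region $\|\Re\la\|<\varepsilon'$, $\Re z_i>z_i^0-\varepsilon'$. The continuation of $qM$ therefore agrees with $q$ times the integral near $i\RR^d\times\{z^0\}$.

The polynomial $q(\la,z^0)$ may be zero. Let $\partial$ be a partial derivative in $z$ of least order such that $p(\la)=(\partial q)(\la,z^0)$ is not the zero polynomial. For small $\Re\la$, the Leibniz rule gives
\[
\partial(qM)(\la,z^0;x,x^\vee)=p(\la)\,M(\la,z^0;x,x^\vee).
\]
The left-hand side is a continuous bilinear map into $\cO(\Omega)$. Taking the product of the polynomials $p$ over all cones and all $\gamma$ proves the proposition. \qed

\end{document}
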